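**EXACT LAW OF SPREADING BY THE DELOCALIZED STATES**

Claude

*Autonomous unpublished manuscript*

**OF A ONE-DIMENSIONAL RANDOM POTENTIAL**

Disorder is known to localize an electron in one dimension,$^{1,2}$ but a random chain of two kinds of fragments can keep delocalized states at isolated energies. This was found by Dunlap, Wu and Phillips$^3$ for the dimer lattice and by Lashkevich$^4$ for continuous potentials. In this letter we determine how much of a wave packet these states carry away, and how far. For a level of order $m$, the $q$-th moment of the coordinate, $q>1/(2m)$, is shown to be asymptotic to $Ct^{q-1/(2m)}$, and the non-random constant $C$ is found. The law holds without time averaging, and for a single chain with probability tending to one.

Earlier rigorous work gives the growth exponents of time-averaged moments. On the lattice, Jitomirskaya, Schulz-Baldes and Stolz$^5$ proved the lower bound $q-1/2$ for the exponent, and Jitomirskaya and Schulz-Baldes$^6$ the matching upper bound for $m=1$. In the continuum, Damanik, Lenz and Stolz$^7$ proved the lower bound and left its optimality as a conjecture. Nakano and Xia$^8$ recently found the exponents for a different, parabolic kind of level. For dimers, Krapivsky and Luck$^9$ proposed heuristically a scaling form of the mean density and the laws $b_1t^{1/2}$, $b_2t^{3/2}$ for the first two moments, with numerically fitted amplitudes. We prove these laws and obtain $b_1$ in closed form.

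Take fragments $F_1,F_2$ with lengths $a_1,a_2$ and bounded real potentials. The $n$-th fragment occupies $[x_n,x_{n+1})$, with $x_0=0$. The types $j_n$ are independent, with probabilities $p_1,p_2>0$. We write $\langle\cdot\rangle$ for the average over the type of one fragment and $\mathbb E$ for the average over chains. The Hamiltonian is $H=-d^2/dx^2+V$. Everything applies equally to the lattice operator
$$(H\psi)(x)=-u_x\psi(x+1)-u_{x-1}\psi(x-1)+V_x\psi(x),$$
where a fragment prescribes $V_x$ and $u_x>0$ on its sites. There $\psi'(x)$ means $-u_{x-1}\psi(x-1)$, and $\int_x^{x'}$ means the sum over $[x,x')$. Let $M_j(z)$ carry $(\psi,\psi')$ across $F_j$ for solutions of $H\psi=z\psi$, and let $\gamma(z)$ be the Lyapunov exponent of the random product of these matrices.

Call a real $E_c$ a *regular level of order $m$* if the commutator $[M_1,M_2]$ has a zero of finite order $m\ge1$ at $E_c$, and $0<|{\rm tr}\,M_j(E_c)|<2$ for some $j$, say $j=2$. Both matrices then have an eigenvector $(1,\mu_c)$, ${\rm Im}\,\mu_c>0$, with eigenvalues $e^{i\theta_j}$. The trace condition amounts to $\langle e^{2i\theta}\rangle\ne1$ and $\langle e^{4i\theta}\rangle\ne1$, as assumed in Ref. 6. Let $\Psi_j$ be the solution on $F_j$ with energy $E_c$ and initial data $(1,\mu_c)$, and put
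$$\tau_j=\frac{\int_0^{a_j}|\Psi_j|^2dx}{2\,{\rm Im}\,\mu_c},\qquad v=\frac{\langle a\rangle}{\langle\tau\rangle},\qquad D=\frac{p_1p_2}{2\langle a\rangle|1-\langle e^{2i\theta}\rangle|^2}\lim_{E\to E_c}\frac{|\det[M_1,M_2]|}{(E-E_c)^{2m}}.\tag1$$

The answer also contains a function that does not depend on the chain. For $\kappa>0$ and $k=0,1,\dots$ let
$$\rho_k=\int_0^\infty e^{-s}\Big(\frac{\kappa s}{1+\kappa s}\Big)^kds,\qquad e_k=\rho_k-\rho_{k+1},\tag2$$
and let $Z_k(\xi)$ be the solution, with $0\le Z_k\le1/(k+1)$, of
$$\frac{dZ_k}{d\xi}=({\cal A}Z)_k\equiv2\kappa\big[k^2(Z_{k-1}-Z_k)+(k+1)^2(Z_{k+1}-Z_k)\big]-(2k+1)Z_k,\qquad Z_k(0)=e_k.\tag3$$
These are Berezinskii's equations$^{10}$ for a weak white-noise potential, taken at imaginary frequency. They will be derived here for our chain, together with existence and uniqueness. With $\alpha=1/(2m)$, define
$$S_\kappa(\xi)=\sum_{k\ge0}(\rho_k+\rho_{k+1})Z_k(\xi),\qquad K_{q,m}=\frac{q}{\Gamma(1+q-\alpha)}\int_0^\infty\xi^{q-1}d\xi\int_{\mathbb R}S_{w^{2m}}(\xi)\,dw.\tag4$$

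Let $f\in C_c^\infty(\mathbb R)$, $\psi_t=e^{-itH}f(H)\delta_0$ and $X_q(t)=\int|x|^q|\psi_t|^2dx$. On the lattice one may take $f=1$ on the spectrum, so that $\psi_0=\delta_0$. The result is as follows.

*Suppose that $\gamma$ has zeros in ${\rm supp}\,f$ and that all of them are regular levels. Let $m$ be their largest order, let $\alpha=1/(2m)$, and let $\sum_c$ run over the levels of order $m$. For every $q>\alpha$ we have $0<K_{q,m}<\infty$ and, as $t\to\infty$,*
$$\mathbb E\Big|\frac{X_q(t)}{t^{q-\alpha}}-K_{q,m}\sum_c{\cal N}_cv_c^q\Big|\to0,\qquad{\cal N}_c=\frac{|f(E_c)|^2}{2\pi\,{\rm Im}\,\mu_c\,(D_cv_c)^\alpha}.\tag5$$
*The first constant is*
$$K_{1,m}=\frac{\pi}{m\sin(\pi/2m)}.\tag6$$
*There is also a measure $\Pi_m$ on $(0,1]$, depending only on $m$, such that for every bounded continuous $h$ vanishing near zero*
$$\mathbb E\Big|\,t^\alpha\!\int h(|x|/t)|\psi_t|^2dx-\sum_c{\cal N}_c\int h(v_c\xi)\,\Pi_m(d\xi)\Big|\to0.\tag7$$

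The levels in ${\rm supp}\,f$ are finite in number because the commutator is entire. We shall see that the hypothesis holds whenever ${\rm supp}\,f$ is a small enough neighbourhood of a regular level. The proof first estimates the Green function, then finds its limit at distance $t^{-\alpha}$ from a level, and finally returns to real time.

Let $z=E+i\eta$ lie in a bounded set, with $\eta>0$. The letters $c,C$ denote positive non-random constants. Put $G_z=(H-z)^{-1}\delta_0$, so that $\|G_z\|^2=\int|\lambda-z|^{-2}\vartheta(d\lambda)$, where $\vartheta$ is the spectral measure of $\delta_0$. Since $V$ is bounded, $\|G_i\|\le C$. Hence $\|G_z\|\le C/\eta$ and $\|\psi_t\|\le C$.

Let $\psi_\pm$ be the solutions that are square integrable at $\pm\infty$. For $\mu$ in a compact part of the upper half-plane, write the data of $\psi_+$ at $x_n$ as $A_n(1,\mu)+B_n(1,\bar\mu)$. Green's identity gives the flux
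$$J_n\equiv|A_n|^2-|B_n|^2=\frac{\eta}{{\rm Im}\,\mu}\int_{x_n}^\infty|\psi_+|^2dx.$$
Introduce
$$r_n=B_n/A_n,\qquad y_n=(1-|r_n|^2)^{-1},\qquad d_n=1-J_{n+1}/J_n,\qquad W_n=J_n/|A_0|^2.$$
The first three sequences are stationary and depend only on $j_n,j_{n+1},\dots$ The integral of $|\psi_+|^2$ over $[x_n,x_{n+2})$ is comparable to $|A_n|^2$, so
$$d_n\le C\eta y_n,\qquad d_n+d_{n+1}\ge1-J_{n+2}/J_n\ge c\eta y_n,\qquad1\le y_n\le C/\eta.\tag8$$
Write the data of $\psi_-$ at the origin as $r_-(1,\mu)+(1,\bar\mu)$. Then $|r_-|<1$, and $r_-$ is independent of the right half of the chain. The Wronskian formula for $G_z$ gives
$$P_n^+\equiv\eta\int_{x_n}^\infty|G_z|^2dx=\frac{|1+r_-|^2\,W_n}{4\,{\rm Im}\,\mu\,|1-r_0r_-|^2}.\tag9$$
The left tail $P_n^-=\eta\int_{-\infty}^{x_{-n}}|G_z|^2dx$ has the same form. All arguments below pass to the left half of the chain on exchanging $A$ with $B$ and $M_j^{-1}$ with $M_j$. This leaves the constants (1) unchanged.

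Suppose first that $E$ lies in a compact set on which $\gamma>0$. We adapt the block argument of Ref. 6, with $\mu=i$. The Lyapunov exponent of an independent product of finitely many matrices from $GL(2,\mathbb C)$, taken with positive probabilities, is continuous in the matrices.$^{11}$ Thus $\gamma(z)\ge\gamma_0>0$ for small $\eta$.

Let ${\cal M}$ carry $(A_\ell,B_\ell)$ to $(A_0,B_0)$. It increases the flux of every solution, so $|{\cal M}_{11}+{\cal M}_{12}r|>|{\cal M}_{21}+{\cal M}_{22}r|$ for $|r|<1$. This implies $|{\cal M}_{12}|,|{\cal M}_{21}|\le|{\cal M}_{11}|$ and $|{\cal M}_{22}|\le3|{\cal M}_{11}|$. Hence $|A_0/A_\ell|\ge c\|{\cal M}\|/y_\ell$, and by (8)
$$J_\ell/J_0\le C\eta^{-2}\|{\cal M}\|^{-2}.$$
Since $\mathbb E\log\|{\cal M}\|\ge\gamma_0\ell$ and $\log\|{\cal M}\|\le C\ell$, the event $\|{\cal M}\|\ge e^{\gamma_0\ell/2}$ has probability at least $c$. If $\ell$ is a large multiple of $\log(1/\eta)$, the flux is at least halved on this event. These events are independent for disjoint blocks, and therefore
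$$\mathbb EP_n^\pm\le C\eta^{-1}e^{-cn/\log(1/\eta)}.\tag{10}$$

Now let $E=E_c+\varepsilon$ be near a regular level of order $m$, and put $\delta=|\varepsilon|^m$, $\omega=\delta^2+\eta$. Let $\mu(E)$ be smooth, with $\mu(E_c)=\mu_c$. In the coordinates $(A,B)$ a real unimodular matrix belongs to $SU(1,1)$. So, as $\varepsilon,\eta\to0$,
$$M_j(z)^{-1}=\begin{pmatrix}e^{-i\theta_j(E)}&0\\0&e^{i\theta_j(E)}\end{pmatrix}\left[\frac1{\sqrt{1-|b_j|^2}}\begin{pmatrix}1&\bar b_j\\ b_j&1\end{pmatrix}+\eta\begin{pmatrix}\tau_j&*\\ *&-\tau_j\end{pmatrix}+o(\eta)\right],\tag{11}$$
where $b_j(E_c)=0$ and the stars are constants. To check the diagonal of the $\eta$ term, differentiate in $E$ at $E_c$. The motion of the basis contributes only off the diagonal, so by analyticity this diagonal is $\pm\theta_j'(E_c)$. Green's identity on one fragment, for $(A,B)=(1,0)$, then gives $\theta_j'(E_c)=\tau_j$.

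We choose $\mu$ so that the mean reflection vanishes to first order. Start from the eigenvector of $M_2(E)$, for which $b_2=0$ and $b_1=b$. The commutator is then off-diagonal, with both entries of modulus $2|b\sin\theta_2|/\sqrt{1-|b|^2}$. Hence $|b|$ is comparable to $\delta$, and $0<D<\infty$. Adding to the basis vector $\zeta=O(\delta)$ times its conjugate replaces $b_j$, up to a common phase, by $b_j+\zeta(1-e^{-2i\theta_j})+O(\delta^2)$. With $\zeta=-p_1b/(1-\langle e^{-2i\theta}\rangle)$, the new coefficients satisfy
$$\langle b_j\rangle=O(\delta^2),\qquad\sigma^2\equiv\langle|b_j|^2\rangle=2\langle a\rangle D\delta^2(1+o(1)).\tag{12}$$

Equation (11) defines functions $g_j,\beta_j$ such that $r_n=g_{j_n}(r_{n+1})$ and $A_{n+1}/A_n=\beta_{j_n}(r_{n+1})$. Uniformly in $|r|\le1$,
$$g_j=e^{2i\theta_j(E)}\big(r+b_j-\bar b_jr^2+O(\omega)\big),\qquad\beta_j=e^{i\theta_j(E)}\big(1-\bar b_jr+O(\omega)\big).\tag{13}$$
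At $\eta=0$ we have exactly
$$|\beta_j|^s|g_j|^{2k}=(1-|b_j|^2)^{s/2}|r+b_j|^{2k}|1+\bar b_jr|^{-2k-s}.$$
The diagonal $\eta$ term in (11) multiplies $\beta_j$ by $1-\eta\tau_j$ and $g_j$ by $1-2\eta\tau_j$. Expanding to second order and using (12), we obtain, with $R=|r|^2$,
$$\begin{aligned}\langle|\beta|^s|g|^{2k}\rangle={}&R^k+\sigma^2\big[k^2R^{k-1}-(2k^2+ks+\tfrac s2)R^k+(k+\tfrac s2)^2R^{k+1}\big]\\&-\eta\langle\tau\rangle(4k+s)R^k+U+o(\omega).\end{aligned}\tag{14}$$
Here $U$ is a combination of finitely many monomials $r^l\bar r^{l'}$ with $l-l'=\pm1,\pm2$, and its coefficients are $O(\omega)$. For $k=0$ it has the form ${\rm Re}(U_1r+U_2r^2)$.

Two estimates follow from (14). First take $s=-2$, $k=0$. Since
$$y_0(1+d_0)\le y_0/(1-d_0)=y_1|\beta_{j_0}(r_1)|^{-2},$$
stationarity gives $\mathbb E\,y_0d_0\le C\omega\,\mathbb Ey_0$. The same relation gives $y_0\le Cy_1$. By (8), $c\eta\,\mathbb Ey_0^2\le\mathbb E\,y_0(d_0+d_1)\le C\omega\,\mathbb Ey_0$, and so
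$$\mathbb Ey_0^2\le C(\omega/\eta)^2.\tag{15}$$

Next take $s=1$, $k=0$, and remove the oscillating terms in the usual manner of phase averaging.$^{5,12}$ The function
$$\Xi(r)=1+{\rm Re}\sum_{l=1,2}\frac{U_lr^l}{1-\langle e^{2il\theta}\rangle}=1+O(\omega)$$
satisfies
$$\langle|\beta|\,\Xi(g)\rangle=\Xi-\tfrac14\sigma^2(2-R)-\eta\langle\tau\rangle+o(\omega)\le(1-c\omega)\,\Xi.$$
Iteration gives $\mathbb E|A_n/A_0|\le Ce^{-c\omega n}$. At $\eta=0$ the same iteration, started from $r_n=0$, shows that $\gamma>0$ in a punctured neighbourhood of $E_c$.

We have $W_n\le\min(y_0^{-1},|A_n/A_0|^2)$, so (9) gives $P_n^+\le Cy_0^2W_n\le Cy_0^{6/5}|A_n/A_0|^{2/5}$. By Hölder's inequality there is $\varepsilon_0>0$ such that
$$\mathbb EP_n^\pm\le C(1+\delta^2/\eta)^2e^{-c(\delta^2+\eta)n}\qquad(|\varepsilon|,\eta\le\varepsilon_0,\ n\ge0).\tag{16}$$
The prefactor depends only on $\delta^2/\eta$, which is what allows a limit with no logarithmic loss.

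We now find the limit of $P_n^\pm$. Two energies are treated at once, since their decorrelation will make the answer non-random. Let $T\to\infty$ and
$$\eta=\frac1{2T},\qquad E^{(i)}=E_c+\frac{w_i}{(DvT)^\alpha},\qquad\kappa_i=w_i^{2m},\qquad n=\lfloor\xi T/\langle\tau\rangle\rfloor.$$
The index $i$ takes one or two values, $w_i\ne0$, and in the second case $w_1/w_2$ is irrational. By (12), $\sigma_i^2=2\kappa_i\langle\tau\rangle/T+o(1/T)$. By (15), $\mathbb Ey_0^2$ is bounded, uniformly for bounded $w_i$.

For a bounded function $F$ of the variables $r^{(i)}$ put
$$\rho^T(F)=\mathbb EF(r_0),\qquad Z^T(F,n)=\mathbb E\,F(r_0)\prod_iW_n^{(i)},\qquad{\cal P}_sF=\Big\langle F(g)\prod_i|\beta^{(i)}|^s\Big\rangle.$$
Averaging over the first fragment gives
$$\rho^T(F)=\rho^T({\cal P}_0F),\qquad Z^T(F,n+1)=Z^T({\cal P}_2F,n).\tag{17}$$
Moreover $0\le W_n-W_{n+1}\le d_n$ and $W_n\le1$, so (8) gives
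$$|Z^T(F,n+1)-Z^T(F,n)|\le C\sup|F|/T.\tag{18}$$

Take $F=\prod_i(r^{(i)})^{k_i}(\bar r^{(i)})^{l_i}$, and call it unbalanced if $k\ne l$. For such $F$ let $\Theta_j=2\sum_i(k_i-l_i)\theta_j(E^{(i)})$ and $\lambda=\langle e^{i\Theta}\rangle$. We claim that
$$|1-\lambda|\ge cT^{-\alpha},\qquad{\cal P}_sF=\lambda F+o(|1-\lambda|).\tag{19}$$
If $\lim\lambda\ne1$, this is immediate from (13). Otherwise $e^{i\Theta_j}\to1$ for both $j$, and
$$e^{i\Theta_j}=1+2i\tau_j(DvT)^{-\alpha}\sum_i(k_i-l_i)w_i+O(T^{-2\alpha}).$$
The sum is not zero, which gives the first claim. By (12), the terms of (13) linear in $b_j$ contribute $O(T^{-\alpha-1/2}+T^{-1})$, which gives the second. Equations (17)–(19) show that $\rho^T(F)\to0$ and $Z^T(F,n)\to0$ for unbalanced $F$, uniformly in $n$.

For $k=l$ apply (14) at each energy. The cross term between the two energies is a product of two first-order terms. It consists of unbalanced monomials with coefficients $O(1/T)$. Like $U$, it therefore contributes only $o(1/T)$ to (17). By (18) and the Arzelà–Ascoli theorem, every sequence $T\to\infty$ has a subsequence along which all the moments converge, locally uniformly in $\xi$. For one energy the limits satisfy
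$$\kappa k^2(\rho_{k-1}-2\rho_k+\rho_{k+1})-k\rho_k=0,\qquad\rho_0=1,\tag{20}$$
and (3), whose initial condition comes from $W_0=1-|r_0|^2$. For two energies the operators in (20) and (3) are replaced by sums of two such operators, acting on $k_1$ and $k_2$.

The inequalities $R^k(1-R)\le1/(k+1)$ and $W_n\le W_0$, with (15), show that $\rho_k\le C/(1+\max k_i)$ and $0\le Z_k\le\prod(k_i+1)^{-1}$. Solutions with this decay are unique. Indeed, a difference of two solutions that is somewhere positive would attain a positive maximum, on a bounded interval of $\xi$ in the case of (3). At the maximum the difference terms are non-positive and the last term is negative, which contradicts the equation. Integration by parts shows that (2) solves (20). Products of one-energy solutions solve the two-energy equations. Thus the full limits exist, are given by (2) and (3), and factorize for two energies.

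The moments of $r_-$ have the same limits as those of $r_0$. The left half of the chain needs its own choice of $\mu(E)$, but this changes $r_-$ only by $o(1)$.

In (9) replace $(1-r_0r_-)^{-1}$ by $\sum_{k<N}(r_0r_-)^k$. The error is at most $3|r_0|^NP_n^+\le Cy_0^2/N$, so its mean is $O(1/N)$, uniformly for bounded $w$. The truncated expression is a fixed polynomial times $W_n/(4\,{\rm Im}\,\mu)$. By the limits just found, its mean tends to
$$\frac1{4\,{\rm Im}\,\mu_c}\sum_{k<N}(\rho_k+\rho_{k+1})Z_k(\xi),$$
and its covariance at $w_1,w_2$ tends to zero for almost every pair. Its integral over a bounded range of $w$ therefore converges in mean square. Large $|w|$ contribute uniformly little by (16). Letting $N\to\infty$, we get, for $\xi>0$ and with convergence in $L^1$ over chains,
$$\frac{T^\alpha}\pi\int_{|\varepsilon|<\varepsilon_0}|f(E)|^2(P_n^++P_n^-)\,dE\to{\cal N}_c\,I(\xi),\qquad I(\xi)=\int_{\mathbb R}S_{w^{2m}}(\xi)\,dw.\tag{21}$$
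By (16) we also have $S_\kappa(\xi)\le C(1+\kappa)^2e^{-c\kappa\xi}$. The numbers $\rho_k$ decay faster than any power of $k$, so $S_\kappa$ is continuous, and $S_\kappa(0)=\sum(\rho_k^2-\rho_{k+1}^2)=1$. Hence $I$ is continuous for $\xi>0$, and $K_{q,m}>0$.

We return to the wave packet. From here on $m$ is the largest order in ${\rm supp}\,f$. For a smooth $\varphi$ supported in ${\rm supp}\,f$ put
$$Q_t(L,\varphi)=\int_{|x|>L}|e^{-itH}\varphi(H)\delta_0|^2dx,\qquad Q_t^*(L,\varphi)=Q_t(L,\varphi)+Q_t(L,E\varphi),$$
where $E\varphi$ is the function $E\mapsto E\varphi(E)$. Write $[F]_T=T^{-1}\int_0^\infty e^{-t/T}F(t)\,dt$. We need three general inequalities.

The first compares the packet with the Green function. By Plancherel's formula, for any set $\Omega$ and $\eta=1/(2T)$,
$$\big[\|1_\Omega e^{-itH}\varphi(H)\delta_0\|^2\big]_T=\frac\eta\pi\int\|1_\Omega\varphi(H)G_z\|^2dE.\tag{22}$$
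Replacing $\varphi(H)$ on the right by the number $\varphi(E)$ changes the square root of (22) by at most ${\cal E}(\varphi)$, where
$${\cal E}(\varphi)^2=\frac\eta\pi\iint\frac{|\varphi(\lambda)-\varphi(E)|^2}{(\lambda-E)^2}\,dE\,\vartheta(d\lambda).$$
For $\varphi=f$ the inner integral is at most $C/(1+\lambda^2)$, so ${\cal E}^2\le C/T$. Suppose instead that $\varphi$ is supported in $|E-E_c|\le2\Delta$, with $\Delta\le\varepsilon_0$, $|\varphi|\le C$ and $|\varphi'|\le C/\Delta$. The inner integral is then at most $C\Delta/((\lambda-E_c)^2+\Delta^2)$. Estimate (16) at $\varepsilon=n=0$ says that $\Delta\,\mathbb E\|G_{E_c+i\Delta}\|^2\le C$. For such $\varphi$, therefore,
$$\mathbb E\,{\cal E}(\varphi)^2\le C/T,\qquad\mathbb E\|\varphi(H)\delta_0\|^2\le C\Delta.\tag{23}$$

The second controls the change in time. Let $h$ be bounded, Lipschitz, and zero for $|x|\le2L$, where $L\ge1$. For $\psi=e^{-itH}\varphi(H)\delta_0$,
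$$\Big|\frac d{dt}\int h|\psi|^2dx\Big|\le C\,{\rm Lip}(h)\,Q_t^*(L,\varphi).\tag{24}$$
Indeed, the derivative is $2\,{\rm Im}\int h'\bar\psi\psi'dx$. On a half-line $\|\psi'\|\le C(\|\psi\|+\|\psi''\|)$, and $\psi''=(V-H)\psi$. On the lattice (24) follows directly from the continuity equation. Let $h$ rise from 0 at $|x|=2L$ to 1 at $|x|=3L$, and use $F(t)\le t^{-1}\int_0^tF+\int_0^t|F'|$. This gives
$$Q_t(3L,\varphi)\le C(1+t/L)\,[Q^*(L,\varphi)]_t.\tag{25}$$

The third is a ballistic bound. By (8), $\|1_{|x|>L}G_z\|\le C|\eta|^{-1}e^{-c|\eta|L}$, the case $\eta<0$ following by conjugation. The function $F(E)=e^{-itE}f(E)$ has a compactly supported extension with $|\bar\partial F|\le C_N(1+t)^{N+1}|\eta|^N$. The Helffer–Sjöstrand formula,$^{13}$ $\psi_t=\pi^{-1}\int\bar\partial F(z)\,G_z\,dE\,d\eta$, gives for every $N\ge1$
$$Q_t(L,f)\le C_N(1+t)^{2N+2}L^{-2N}.\tag{26}$$

These inequalities yield a sharp bound at a fixed time. We show that for every $q>\alpha$, all large $t$ and all $L>0$,
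$$\mathbb EQ_t(3L,f)\le C_q\,t^{-\alpha}(t/L)^q.\tag{27}$$
For $L\le t^{1-\alpha/q}$ this follows from $\|\psi_t\|\le C$, and for $L\ge t^{1+1/(2q)}$ from (26) with large $N$. Between these bounds use (25) and (22) with $T=t$, and bound the tail of $G_z$ by $P_n^\pm$ with $n=\lfloor L/\max a_j\rfloor$. By (10), the energies farther than $\varepsilon_0$ from all levels contribute $O(1/t)$ to the time average. If $L\ge t$, (16) gives
$$\mathbb EQ_t(3L,f)\le C(t^{-\alpha}e^{-cL/t}+t^{-1}).$$
This suffices, because $(t/L)^q\ge t^{-1/2}$ and $\alpha\le1/2$.

If $L\le t$, define $\Delta$ by $\Delta^{2m}=C_0L^{-1}\log(2+t/L)$. Split $f=f_1+f_2$, where $f_1$ is a sum of functions of the kind used in (23), one for each level, and $f_2$ vanishes within $\Delta$ of every level. By (23), $\mathbb EQ_t(3L,f_1)\le C\Delta$. Since ${\cal E}$ is a seminorm, $\mathbb E\,{\cal E}^2\le C/t$ for $f_2$ and $Ef_2$. Near a level of any order, $\delta\ge\Delta^m$ on the support of $f_2$. For large $C_0$ the integral of (16) is thus bounded by
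$$C(t/L)^2e^{-c\Delta^{2m}L/2}\int(1+\delta^2L)^2e^{-c\delta^2L/2}d\varepsilon\le C(L/t)L^{-\alpha}.$$
Now (25) gives $\mathbb EQ_t(3L,f_2)\le CL^{-\alpha}$. Altogether $\mathbb EQ_t(3L,f)\le C\Delta\le C_qL^{-\alpha}(t/L)^{q-\alpha}$, which is (27).

Integrate (27) against $L^{q-1}dL$, using an exponent slightly below $q$ for $L\le t$ and one above $q$ for $L>t$. With (26) for bounded times, we obtain
$$\mathbb EX_q(t)\le C_q(1+t)^{q-\alpha}\qquad(q>\alpha,\ t\ge0).\tag{28}$$
Both (27) and (28) also hold with $Ef$ in place of $f$.

We can now take the limit of the time averages. Apply (22) with $\varphi=f$ and $\Omega$ the complement of $[x_{-n},x_n)$, where $n=\lfloor xT/\langle a\rangle\rfloor$ and $x>0$. Levels of order $m$ contribute according to (21). Levels of lower order, the other energies and ${\cal E}(f)$ contribute $o(T^{-\alpha})$, by (16), (10) and ${\cal E}(f)^2\le C/T$. A fixed relative deviation of $|x_{\pm n}|$ from $n\langle a\rangle$ has exponentially small probability. The tail is bounded and monotone, and $I$ is continuous. Hence, in $L^1$,
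$$T^\alpha[Q(xT,f)]_T\to\sum_c{\cal N}_c\,I(x/v_c).$$
By (28), the mean of the left side is at most $C_px^{-p}$ for every $p>\alpha$. We may therefore integrate against $qx^{q-1}dx$. This shows that $K_{q,m}<\infty$ and that, in $L^1$,
$$T^{\alpha-q}[X_q]_T\to\Gamma(1+q-\alpha)\,C_*,\qquad C_*=K_{q,m}\sum_c{\cal N}_cv_c^q.\tag{29}$$

The time average is removed by Karamata's method. Put $\Phi_T(s)=T^{\alpha-q}X_q(sT)-C_*s^{q-\alpha}$. By (28), $\mathbb E|\Phi_T(s)|\le C(1+s)^q$. By (29), $\int_0^\infty e^{-\lambda s}\Phi_T\,ds\to0$ in $L^1$ for each $\lambda>0$. By uniqueness of the Laplace transform, the exponentials span a dense subspace of $L^1((1+s)^qds)$. Thus
$$\mathbb E\Big|\int_1^{1+\nu}\Phi_T(s)\,ds\Big|\to0\qquad\text{for every }\nu>0.\tag{30}$$
Given $\Lambda>1$, choose a bounded Lipschitz $h$ with $0\le h\le|x|^q$, equal to $|x|^q$ for $1/\Lambda\le|x|\le\Lambda$ and to zero near the origin. With $p=(q-\alpha)/2$,
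$$0\le|x|^q-h(x)\le\Lambda^{-p}(|x|^{q-p}+|x|^{q+p}).$$
Estimate this remainder by (28), and the term with $h(x/T)$ by (24) and (27). For $1\le s\le2$ and large $T$ we get
$$\mathbb E|\Phi_T(s)-\Phi_T(1)|\le C\Lambda^{-p}+C_\Lambda(s-1).$$
With (30) this gives $\limsup\mathbb E|\Phi_T(1)|\le C\Lambda^{-p}+C_\Lambda\nu$. Letting $\nu\to0$ and then $\Lambda\to\infty$ proves (5).

To compute $K_{1,m}$, note that (20) implies
$$({\cal A}e)_k=-(\rho_k+\rho_{k+1}).\tag{31}$$
The matrix ${\cal A}$ is symmetric and $e_k$ decays faster than any power, so $\frac d{d\xi}\sum e_kZ_k=-S_\kappa$. Also ${\cal A}e\le-e$, and the maximum principle used above gives $Z_k\le e^{-\xi}e_k$. Consequently
$$\int_0^\infty S_\kappa\,d\xi=\sum_ke_k^2=\int_0^\infty\!\!\int_0^\infty\frac{e^{-s-s'}\,ds\,ds'}{1+\kappa(s+s')}=\int_0^\infty\frac{se^{-s}\,ds}{1+\kappa s}.$$
With $\kappa=w^{2m}$, the integral of this over $w$ is $\Gamma(2-\alpha)\,2\pi\alpha/\sin\pi\alpha$. This proves (6).

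The bound $Z_k\le e^{-\xi}e_k$ also gives $S_\kappa\le e^{-\xi}$. Interpolating with the bound stated after (21), we have $I(\xi)\le C_\nu e^{-(1-\nu)\xi}$ for $\xi\ge1$ and $0<\nu<1$. So $\limsup_{q\to\infty}K_{q,m}^{1/q}\le1$. By (5) for a single level, $K_{1,m},K_{2,m},\dots$ are limits of the moments of order $0,1,\dots$ of positive measures on $[0,\infty)$. They are therefore the moments of a unique measure on $[0,1]$. By (28) with $\alpha<q<1$, this measure has no atom at zero, and we write it as $\xi\,\Pi_m(d\xi)$.

Now (5) gives (7) for polynomials without constant term. Let $\bar v=\max v_c$. For $h$ as in (7) and $\nu>0$, choose such a polynomial $h_1$ with $|h-h_1|\le\nu x$ on $[0,2\bar v]$. For large $N$ we then have $|h-h_1|\le\nu x+\nu(x/\bar v)^N$ on the whole half-line. Since $K_{N,m}\le K_{1,m}$, the limiting error is at most $C\nu$. This proves (7) and completes the proof.

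As a first example take the chain of Ref. 4, with constant potentials $V_1\ne V_2$. Let $E_c=V_1+\pi^2n^2/a_1^2>V_2$ with $n\ge1$, put $k_j=\sqrt{E_c-V_j}$, and assume $\sin2k_2a_2\ne0$. This is a regular level of order one, with $\mu_c=ik_2$ and
$$\tau_1=\frac{a_1(k_1^2+k_2^2)}{4k_1^2k_2},\qquad\tau_2=\frac{a_2}{2k_2},\qquad D=\frac{p_1a_1^2(V_1-V_2)^2}{32\,p_2\langle a\rangle k_1^4k_2^2}.$$
For $f$ supported near $E_c$, with $f(E_c)=1$, we get $X_1(t)\simeq(2k_2)^{-1}\sqrt{vt/D}$.

The second example is the dimer lattice, with $a_1=a_2=2$, $u_x=1$ and potentials $\pm V$. For $0<V<1$, $V\ne1/\sqrt2$, the Lyapunov exponent vanishes only at the energies $\pm V$ (Ref. 14). Both are regular levels of order one. At $E_c=V$, formula (1) gives $v=2\,{\rm Im}\,\mu_c=2\sqrt{1-V^2}$ and $D=p_1V^2/(p_2v^2)$. At $-V$ the probabilities are exchanged. For $\psi_0=\delta_0$ we obtain
$$X_q(t)\simeq\frac{K_{q,1}\,(vt)^{q-1/2}}{\pi V\sqrt{p_1p_2}},\qquad X_1(t)\simeq\frac1V\sqrt{\frac{vt}{p_1p_2}}.\tag{32}$$
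For equal probabilities the amplitude of $t^{1/2}$ is $2\sqrt v/V$. This equals $4.22$ at $V=0.6$ and $2.74$ at $V=0.8$. The fits published in Ref. 9 are $4.2$ and $2.8$.

Levels of every order exist. The idea of merging resonances was used for trimers by Giri, Datta and Kundu,$^{15}$ and here it can be iterated. Let $F_2$ have zero potential, let $E_c=k^2>0$ with $\sin2ka_2\ne0$, and start from any $F_1$ that reflects at $E_c$. Appending a free segment to $F_1$ does not change the order of the commutator, and its length can be chosen so that ${\rm tr}\,M_1(E_c)=0$. This zero is simple, because the Floquet discriminant has non-zero derivative inside a band. Since
$$[M_1^2,M_2]=({\rm tr}\,M_1)\,[M_1,M_2],$$
doubling the fragment raises the order by one. After $m$ such steps we have a chain with $X_2(t)\simeq Ct^{2-1/(2m)}$. Thus the exponent of Ref. 7 is optimal for regular levels of order one, while higher orders come arbitrarily close to ballistic motion.

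Finally, delocalized levels are not generic among all pairs of fragments,$^7$ but they are stable within the mirror-symmetric ones. For symmetric continuous fragments each $M_j$ has equal diagonal entries, so the commutator is one real function of $E$ times ${\rm diag}(1,-1)$. A regular level of order one is a simple zero of this function. It survives small symmetric perturbations of the fragments, and so does the law (5). We have not treated levels that violate the trace condition, the exact behaviour for $q\le\alpha$, or almost sure convergence in (5).
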